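# Iwasawa's formula for the Shafarevich–Tate groups of a de Rham representation

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $p$ be an odd prime and $V$ a geometric $p$-adic representation of the Galois group of a number field. Suppose that, along the cyclotomic $\mathbf Z_p$-extension, $V$ and $V^*(1)$ have no invariants and have Selmer groups of bounded dimension. We prove that the orders of the Bloch–Kato Shafarevich–Tate groups obey an exact formula of Iwasawa type with periodic coefficients. No condition is imposed on the Hodge–Tate weights, the slopes or the ramification at $p$. For newforms of any weight $\geq 2$ and any level the result is unconditional.

## 1 Introduction

**1.1** Let $p$ be an odd prime, $F$ a number field and $F_\infty=\bigcup F_n$ its cyclotomic $\mathbf Z_p$-extension. Let $V$ be a finite-dimensional $\mathbf Q_p$-representation of $G_F$, unramified almost everywhere and de Rham above $p$, and let $T$ be a stable lattice. Bloch and Kato [4] define Selmer groups $H^1_f$ and finite groups
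$$Ш(F_n,V/T)=H^1_f(F_n,V/T)/H^1_f(F_n,V/T)_{\rm div}.$$
Write $p^{s_n}$ for the order of this group. When $T=\mathbf Z_p$ it is dual to the $p$-class group, and Iwasawa [11] proved that $s_n=\mu p^n+\lambda n+\nu$ for large $n$.

**Question 1.2** Suppose that the Selmer groups of $V$ and $V^*(1)$ have bounded dimension in the tower. Is $s_n$ given, for large $n$, by an exact formula of this kind?

**Remark 1.3** (i) For abelian varieties with good ordinary reduction the answer comes from Mazur's control theorem [22]. Ochiai [23] proved a control theorem for more general ordinary representations.

(ii) At supersingular primes control fails. For elliptic curves over $\mathbf Q$, formulae depending on the parity of $n$ were found by Kurihara [18], Perrin-Riou [25], Kobayashi [17] and Sprung [29], and on the analytic side by Pollack [26]. Further cases in weight two are treated in [20], [10] and [9], the last for CM curves with potentially supersingular reduction.

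(iii) For non-ordinary modular forms of higher weight, Lei, Loeffler and Zerbes [21] obtained upper bounds for $s_n$, assuming that the level is prime to $p$ and restricting the weight and the slope. We know of no exact formula in the literature for such forms. One difficulty is that, in the absence of a formal group, the size of the lattice $H^1_f$ at $p$ is unknown. Bounds for the corresponding Tamagawa numbers are given in [19] and [21].

**1.4** We shall answer Question 1.2 under the following hypotheses.

(H1) $H^0(F_\infty,V)=H^0(F_\infty,V^*(1))=0$.

(H2) The dimensions of $H^1_f(F_n,V)$ and $H^1_f(F_n,V^*(1))$ are bounded.

For semisimple $V$, (H1) excludes only constituents which factor through $G(F_\infty/F)$, and their Tate duals. The next result is proved in §6.2.

**Theorem 1.5**

*Assume* (H1) *and* (H2). *Then there exist an integer $m\geq1$ and rational numbers $\lambda,\mu_c,\nu_c$ $(c\in\mathbf Z/m)$ such that*
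$$s_n=\mu_c\,p^n+\lambda n+\nu_c$$
*for all sufficiently large $n\equiv c\pmod m$.*

**Corollary 1.6**

*Let $f$ be a newform of weight $k\geq2$, of any level and character, and let $V_f$ be its cohomological representation at a prime above the odd prime $p$. Let $F/\mathbf Q$ be abelian and $1\leq j\leq k-1$. Then the formula of Theorem 1.5 holds for every stable lattice in $V_f(j)$.*

We do not compute $m$ or the coefficients, and we do not treat $p=2$.

Here is the plan of the proof. Up to classical terms, $s_n-s_{n-1}$ is the length of the cokernel of a map between two $\mathbf Z_p[\zeta_{p^n}]$-lattices, so it is measured by a ratio of two determinants. After analytic preliminaries in §2, we construct in §3 a transform which converts the Galois action on Iwasawa cohomology into multiplication by functions. The numerator is evaluated in §4, where the main point is that it cannot tend to zero without vanishing. The denominator, which carries the Tamagawa number, is evaluated in §5. The global argument is in §6.

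A sequence will be called *regular* if, on each residue class to some modulus, it equals $\alpha p^n+\beta$ for large $n$, with $\alpha,\beta\in\mathbf Q$.

## 2 Functions with boundary values

**2.1** Put $\mathbf A^+=W(\mathcal O_{\mathbf C_p^\flat})$, $\mathbf A=W(\mathbf C_p^\flat)$ and $\mathbf B=\mathbf A[1/p]$. Let $\sigma$ be the Frobenius of $\breve{\mathbf Q}_p=W(\overline{\mathbf F}_p)[1/p]$, and normalise $v(p)=1$. Choose compatible roots of unity $\zeta_n$ of order $p^n$, and put $X=[(\zeta_n)_n]$ and $t=\log X$. We use the norms
$$\Big|\sum p^i[x_i]\Big|_r=\sup_i p^{-i}|x_i|^r\qquad(r>0),$$
and write $|\cdot|_0$ for the $p$-adic norm on $\mathbf B$.

For a closed interval $I\subset(0,\infty)$ let $\mathbf B_I$ be the usual completion, whose elements we call *holomorphic on $I$*. A function is *meromorphic* if its product with some power of $t$ is holomorphic. Set
$$r_j=2p^{-j},\qquad I_j=[r_{j+1},r_j],\qquad \|f\|_j=\max(|f|_{r_j},|f|_{r_{j+1}}).$$
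The *circle* $r_j$ is the interval $[r_j,r_j]$. Estimates for meromorphic functions on $I_j$ always refer to $\|\cdot\|_j$. Let $\mathbf B_j^\dagger\subset\mathbf B$ consist of the elements with $p^{-i}|x_i|^{r_j}\to0$. Let $\mathbf B_j^+$, the ring of the interval $[r_j,\infty]$, be the completion of $\mathbf A^+[1/p]$ for $|\cdot|_{r_j}$.

We recall the following facts ([8] Chapters 1–2; [15] §§4–5; [14] §3).

(a) The norms are multiplicative, $|\varphi x|_r=|x|_{pr}$, and $\log|x|_r$ is convex in $r$. Holomorphic functions on adjacent intervals glue if they agree on the common circle.

(b) The bounded holomorphic functions on $(0,r_j]$ form $\mathbf B_j^\dagger$, and for these $|x|_r\to|x|_0$ as $r\to0$. The union $\mathbf B^\dagger$ of these rings is a field. A $\varphi^m$-invariant germ of a holomorphic function at $r=0$ lies in the unramified field $\mathbf Q_{p^m}$.

(c) The element $t$ generates the kernel of the contracting map $\theta\varphi^{-j}:\mathbf B_{I_j}\to\mathbf C_p$. It is a unit on each circle $r_j$, and $|t|_{r_j}=p^j|t|_{r_0}$.

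Kedlaya's theorems on vector bundles over the punctured spectrum of $\mathbf A^+$ ([14] Theorems 2.7 and 3.9) give the following.

(d) We have $\mathbf B_j^\dagger\cap\mathbf B_j^+=\mathbf A^+[1/p]$ and, in every rank,
$$GL(\mathbf B_{[r_j,r_j]})=GL(\mathbf A\cap\mathbf B_j^\dagger)\,GL(\mathbf B_j^+),\qquad GL(\mathbf B)=GL(\mathbf A)\,GL(\mathbf A^+[1/p]).$$

**Lemma 2.2**

*For $j>j_0$ let $c_j$ be a square matrix, holomorphic on the circle $r_j$. Suppose that the norms of the $c_j$ are at most $\delta$ and tend to zero.*

*(i) There are matrices $h_j$ over $\mathbf B_{I_j}$ $(j\geq j_0)$ with $\|h_j\|_j\leq\delta$ and $h_j-h_{j-1}=c_j$.*

*(ii) If $\delta<1$ there are matrices $h_j$ over $\mathbf B_{I_j}$ with $\|h_j-1\|_j\leq\delta$ and $h_j=(1+c_j)h_{j-1}$.*

*In both cases $h_{j_0}$ is defined over $\mathbf B^+_{j_0+1}$.*

**Proof**

Split a finite sum $\sum p^i[x_i]$ according as $|x_i|>1$ or not. By successive approximation we obtain $c_j=c_j^\dagger+c_j^+$, with summands over $\mathbf B_j^\dagger$ and $\mathbf B_j^+$ which are bounded by $|c_j|_{r_j}$ throughout their domains. For (i) take $h_j=\sum_{i\leq j}c_i^\dagger-\sum_{i>j}c_i^+$. With this choice
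$$(1+h_j)^{-1}(1+c_j)(1+h_{j-1})=1+c_j',\qquad |c'_j|_{r_j}\leq\delta|c_j|_{r_j},$$
and iteration gives (ii). □

The same proof applies to Laurent series in $X-1$, split into negative and non-negative powers.

**2.3** For meromorphic $f$ put $\delta_j(f)=\inf\{\|f-u\|_j:u\in\mathbf B_{I_j}\}$. Let $\mathcal O$ be the ring of germs at $r=0$ of meromorphic functions for which $\|f\|_j$ is bounded and $\delta_j(f)\to0$.

Suppose that $f\in\mathcal O$ and $\delta_j(f)<\delta$ for $j\geq j_0$. Apply Lemma 2.2(i) to the differences of holomorphic approximations on consecutive intervals. This gives $f'\in\mathbf B^\dagger_{j_0}$ with
$$\|f-f'\|_j\leq\delta\qquad(j\geq j_0).\tag{2.3.1}$$
As $\delta\to0$ the $f'$ converge $p$-adically to a *boundary value* $f^\partial\in\mathbf B$. The map $f\mapsto f^\partial$ is a ring homomorphism. It is the identity on $\mathbf B^\dagger$, commutes with $\varphi$ and the Galois action, and satisfies $|f^\partial|_0=\lim|f|_{r_j}$.

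The lemma also allows us to prescribe poles. If $\pi_j\in t^{-l}\mathbf B_{I_j}$ $(j\geq0)$ and $\delta_j(\pi_j)\to0$, then some $f\in\mathcal O$, defined on $(0,r_0]$, has $f-\pi_j$ holomorphic on $I_j$ for every $j$.

**Lemma 2.4**

*Let $\ell:\mathbf C_p^N\to\mathbf C_p$ be linear and let $\mathfrak K$ be its kernel on $\breve{\mathbf Q}_p^N$. Let $\mathcal Y\subset\mathbf B^N$ be a finite set which is not contained in $\sigma^\nu(\mathfrak K)\otimes\mathbf B$ for any $\nu\in c+m\widehat{\mathbf Z}$. Restrict $n$ to the class $c$ modulo $m$.*

*(i) If $\mathcal Y\subset(\mathbf B^\dagger)^N$ then $p^n\min_{Y\in\mathcal Y}v(\ell\theta\varphi^{-n}Y)$ is regular.*

*(ii) There is $C>0$ such that every set $\mathcal Y'\subset(\mathbf B^\dagger)^N$ which is $p$-adically close enough to $\mathcal Y$ satisfies the hypothesis, and has $\max_{Y\in\mathcal Y'}|\ell\theta\varphi^{-n}Y|>C$ for large $n$.*

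**Proof**

The field $\breve{\mathbf Q}_p$ is complete, discretely valued, and has the same residue field as $\mathbf C_p$. Hence $\ell=\sum\ell_ia_i$, where the $a_i$ are linear forms over $\breve{\mathbf Q}_p$ and the $\ell_i\in\mathbf C_p$ have valuations which are distinct modulo $\mathbf Z$. Then
$$\ell\theta\varphi^{-n}Y=\sum_i\ell_i\,\theta\varphi^{-n}(y_i(n)),\qquad y_i(\nu)=\sigma^\nu(a_i)(Y).$$
Modulo any power of $p$, the element $y_i(\nu)$ is locally constant in $\nu$. By hypothesis and compactness, $\max_{Y,i}|\ell_i||y_i(\nu)|_0$ is bounded away from zero on $c+m\widehat{\mathbf Z}$. It is unchanged by a small perturbation of $\mathcal Y$.

If $y=p^k[y_k]+\cdots$ stays in a bounded subset of $\mathbf B_j^\dagger$, with $k$ and $y_k\neq0$ fixed, then $v(\theta\varphi^{-n}y)=k+v(y_k)/p^n$ for large $n$, uniformly in $y$. If instead $y\in p^k\mathbf A$, this valuation is at least $k-o(1)$. Therefore, on a sufficiently small residue class, each $Y$ relevant to the minimum has a single dominant term, with fixed $i$, $k$ and $y_k$. Both assertions follow. □

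## 3 A Mellin transform for de Rham representations

**3.1** In §§3–5, $V$ is a de Rham representation of $G_{\mathbf Q_p}$ with lattice $T$. Put $K_n=\mathbf Q_p(\zeta_n)$ and write $\sigma_a$ $(a\in\mathbf Z_p^*)$ for the elements of $G(K_\infty/\mathbf Q_p)$.

For large $n$ let $\mathcal R_n\subset\mathbf B_{I_n}$ be the ring of $\mathbf Q_p$-analytic functions of $X$ on the corresponding annulus. It is a principal ideal domain, on which $|\cdot|_r$ is the Gauss norm of radius $\varrho=|X-1|_r$. Let $D(T)$, $D^\dagger(T)$ and $D_{\rm rig}$ be the usual $(\varphi,\Gamma)$-modules [5], and let $D_n\subset V\otimes\mathbf B_{I_n}$ be the resulting $\mathcal R_n$-module.

Choose $h\geq0$ with $\mathrm{Fil}^{h+1}D_{\rm dR}(V)=0$ and put $\mathcal D=t^{-h}D_{\rm dR}(V)$. Let $\mathbf e_i$ be a basis of $\mathcal D$ adapted to the filtration. For $n\geq n_0$ the map $\iota_n=\varphi^{-n}$ identifies $K_n[[t]]\otimes D_n$ with
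$$\bigoplus_iK_n[[t]]\,t^{w_i}\mathbf e_i,$$
for certain integers $w_i\geq0$ ([1] §5). The $t^h\mathbf e_i$ with $w_i\leq h$ span $\mathrm{Fil}^0D_{\rm dR}(V)$. Following Berger, set
$$N_n=\{z\in D_n[1/t]:\iota_nz\in K_n[[t]]\otimes\mathcal D\}.$$
This module has a connection $\partial$ over $X\,d/dX$, with $\iota_n\partial=p^n(d/dt)\iota_n$ and $\partial\varphi=p\varphi\partial$. Frobenius carries a basis of $N_n$ to a basis of $N_{n+1}$.

We norm $V\otimes\mathbf B_I$ by means of $T$. Fix a basis $\mathbf d$ of $D^\dagger(T)$. Enlarge $n_0$ so that its matrix in a basis of $T$, and the inverse matrix, have norm less than $p^{1/3}$ on $(0,r_{n_0}]$.

**3.2** *The operator $\mathfrak m$*

Our transform is an analytic version of Colmez's direct image under a change of variable ([7] Chapter V). Rodrigues Jacinto [27] also uses functions of $\partial$ near the boundary of the disc to interpolate dual exponentials.

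Let $f$ be a basis of $N_{n_0}$ and give $N_n$ the norms defined by $\varphi^{n-n_0}f$. There is an integer $b\geq2$, independent of $n$, such that
$$\Big|\binom{\partial}{i}\Big|_r\leq\varrho^{-bi}\qquad(i\geq0,\ r\in I_n).\tag{3.2.1}$$
Indeed, this holds on functions, while on the basis we have
$$(1+u)^\partial\varphi^{j}f=\varphi^j(e^{s\partial}f),\qquad j=n-n_0,\quad s=\log(1+u)^{p^j}.$$
For small $|s|$ the series $e^{s\partial}f$ converges and is close to $f$. Since $\varrho^{p^j}$ is bounded away from $1$, the quantity $(1+u)^{p^j}-1$ is as small as we please on $|u|\leq\varrho^b$, uniformly in $j$, once $b$ is large. This proves (3.2.1). Enlarging $b$, we obtain the same estimate on the two boundary circles for the basis $\varphi^{n-n_0}\mathbf d$.

Put $\beta=b+1$ and fix $k\geq n_0$ with $p^{k-1}\geq2\beta$. Let $g(x)=p^{-k}\log(1+p^kx)$ and form the Mahler expansion
$$(1+p^kx)^hX^{g(x)-x}=\sum_{i\geq0}c_i\binom xi,\qquad c_i\in\mathbf Z_p[[X-1]],\quad c_0=1.$$
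We claim that $|c_i|_r\leq\varrho^{\beta i}$ when $\varrho^{2\beta}\geq1/p$. The functions of $x$ satisfying these bounds form a closed ring which contains $1+p^kx$. The function $X^{g(x)-x}$ is a product of factors
$$X^{ax^j}=\sum_l(X^a-1)^l\binom{x^j}{l},\qquad j\geq2,\quad v(a)\geq k+j-2.$$
Here $\binom{x^j}{l}$ is integer-valued of degree $jl$. Also $|X^a-1|_r\leq\max_sp^{-s}\varrho^{p^{v(a)-s}}\leq\varrho^{\beta j}$, as one sees by separating $s\geq j/2$ from $s<j/2$. The claim follows.

Hence, for large $n$,
$$\mathfrak m=\sum_ic_i\binom{\partial}{i}$$
converges on $N_n$, and $\mathfrak m-1$ has norm at most $\varrho$ for each of the norms just considered. These operators agree on common circles.

The proof of (3.2.1) also shows that $\iota_n$ trivialises $N_n$ over the disc $|X-\zeta_n|\leq|\zeta_n-1|^b$. Thus a section has *values* in $K_n\otimes\mathcal D$ at the $K_n$-points of this disc. Its value at $\zeta_ne^\tau$, for $\tau\in p\mathbf Z_p$, is obtained by putting $t=p^n\tau$ in its image under $\iota_n$.

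**Proposition 3.3**

*Let $n$ be large, let $a$ run through $(1+p^k\mathbf Z_p)/(1+p^{n+k}\mathbf Z_p)$, and put $\chi(a)=\zeta_n^{\log(a)/p^k}$. For $z\in N_n$ and $j\geq0$ set*
$$z^{(j)}=(p^{n+k}d/dt)^j\,\iota_{n+k}(X\varphi^kz)\big|_{t=0}\in K_{n+k}\otimes\mathcal D .$$
*Then*
$$\sum_a\chi(a)^{-1}(\sigma_a\otimes1)z^{(j)}=\Big(\sum_a\chi(a)^{-1}\zeta_{n+k}^a\Big)\cdot(\mathfrak mz)\big(\zeta_ne^{(j-h)p^k}\big).$$

**Proof**

We have $z^{(j)}=\zeta_{n+k}\cdot((1+p^k\partial)^jz)(\zeta_n)$. The points $\zeta_n^a$ lie in the disc of §3.2. At each of them the value of $\varphi^{n-n_0}f$ is the constant term of $\iota_{n_0}f$, which is fixed by $\sigma_a\otimes 1$ because $k\geq n_0$. So the left side equals
$$\sum_a\chi(a)^{-1}\zeta_{n+k}^a\,((1+p^k\partial)^jz)(\zeta_n^a).$$
Both sides are now continuous linear functions of the coordinates of $z$ on the disc. It suffices to take $z=X^c\mathbf e_i$ with $c\geq0$. Then both sides equal the Gauss sum times $\chi(1+p^kc)(1+p^kc)^j\mathbf e_i$. □

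**3.4** *The map $y$*

Let $M$ be the Iwasawa cohomology $H^1_{\rm Iw}$ of $T$ over the cyclotomic $\mathbf Z_p$-extension of $\mathbf Q_p$. By [6] it is the module of $\mu_{p-1}$-invariants in $D(T)^{\psi=1}=D^\dagger(T)^{\psi=1}$. Put $\gamma=\sigma_{\exp(p^k)}$, identify $\Lambda=\mathbf Z_p[[\gamma-1]]$ with $\mathbf Z_p[[X-1]]$, and write $\omega_n=X^{p^n}-1$. Then $M$ is finitely generated of $\Lambda$-rank $p^{k-1}\dim V$, and its torsion is finitely generated over $\mathbf Z_p$.

For $x\in M$ write
$$(1-\varphi)x=\sum_a\sigma_a(X\varphi^kz_a),$$
where $a$ runs through a $\mu_{p-1}$-stable set of representatives of $(\mathbf Z/p^k)^*$. Taking one $a$ from each $\mu_{p-1}$-orbit, define
$$y(x)=(\mathfrak mz_a)_a .$$
This is a meromorphic function with values in $\mathbf V=V^{\oplus p^{k-1}}$. Let $\mathbf T$ be the corresponding lattice. From now on $D_n$, $N_n$, $\mathcal D$, $\mathbf e_i$ and $w_i$ refer to $\mathbf V$, and we put
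$$d=\#\{i:w_i\leq h\}=p^{k-1}\dim\mathrm{Fil}^0D_{\rm dR}(V).$$

Proposition 3.3 has three consequences.

(i) *The map $y$ is $\Lambda$-linear.* Applying $\gamma$ to $X\varphi^kz$ multiplies the left side of Proposition 3.3 by $\zeta_ne^{(j-h)p^k}$. Thus $y(\gamma x)$ and $Xy(x)$ agree at infinitely many points of each annulus.

(ii) Say that a section of $N_n$ has *type $\varepsilon$* if its $i$-th coordinate vanishes at $\zeta_ne^{(j-h)\varepsilon}$ whenever $0\leq j<w_i$. Then *$y(x)$ has type $p^k$, and hence $\sigma_ay(x)$ has type $p^k/a$.*

(iii) Put $\mathcal E_n(x)=y(x)(\zeta_n)\in\bigoplus_{w_i\leq h}K_n\mathbf e_i$. Let $x_{n+k}$ be the image of $x$ in $H^1(K_{n+k},V)$. Then *$\mathcal E_n(x)=0$ if and only if $\exp^*(x_{n+k})$ has zero component in the kernel of the trace to $K_{n+k-1}$.*

To see (iii), recall that $\exp^*(x_{n+k})$ is a non-zero multiple of the coefficient of $t^0$ in $\iota_{n+k}x\in K_{n+k}((t))\otimes D_{\rm dR}(V)$ ([6] Théorème IV.2.1; see also [2]). Its trace-zero component comes from $(1-\varphi)x$, and is the direct sum of the contributions of the $z_a$. Finally, $\zeta_{n+k}K_n$ is an irreducible $\mathbf Q_p[\gamma]$-module containing the character $\chi$, so $\sum\chi(a)^{-1}\sigma_a$ is injective on it. Now take $j=h$ in Proposition 3.3.

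**3.5** *Adapted bases*

Put $w_i'=w_i+1$ if $w_i\leq h$, and $w_i'=w_i$ otherwise. The lattices $\bigoplus K_n[[t]]t^{w_i'}\mathbf e_i$ depend only on the filtration. They define a $(\varphi,\Gamma)$-submodule $D'$ of $D_{\rm rig}(\mathbf V)$ containing $tD_{\rm rig}(\mathbf V)$ ([3] §II.1). The slope filtration of $D'$ [13] induces, by saturation, a flag in each $N_n$ and a flag in $\mathcal D$. We call all of these *the flag*, and choose the $\mathbf e_i$ adapted to it as well.

Let $q\geq1$ and $w=\max(h,\max w_i)$. For a large $n_2$ choose a basis $f_i$ of $N_{n_2}$, adapted to the flag, such that $\iota_{n_2}f_i$ is a unit multiple of $\mathbf e_i$ modulo $t^{q+w+1}$. This is possible because elementary matrices lift from $K_{n_2}[t]/t^{q+w+1}$ to $\mathcal R_{n_2}$. Then
$$\mathbf b_i=t^{w_i}\varphi^{-n_2}f_i$$
is a basis of $\mathbf V\otimes\mathbf B_{I_0}$.

Fix $\varepsilon\in p^k\mathbf Z_p^*$. At the points $\zeta_ne^{(j-h)\varepsilon}$ $(0\leq j\leq w)$ the value of $\varphi^{n-n_2}f_i$ is a multiple of $\mathbf e_i$ up to $O(p^{-n(q+w+1)})$. Lift the errors using $\mathbf Z_p[X]$, and remove them by Lagrange interpolation in $t$, which costs a factor $O(p^{nw})$. We obtain a basis
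$$f_i^{(n)}=\varphi^{n-n_2}f_i+O(p^{-nq})$$
of $N_n$, adapted to the flag, whose values at these points are non-zero multiples of the $\mathbf e_i$. Consequently the sections of type $\varepsilon$ have the basis
$$P_i(t,\varepsilon)f_i^{(n)},\qquad P_i(t,\varepsilon)=\prod_{0\leq j<w_i}(t-(j-h)\varepsilon).$$

Write such a section as $z=\sum a_ip^{nw_i}P_if_i^{(n)}$ and put $u=\sum\varphi^{-n}(a_i)\mathbf b_i\in\mathbf V\otimes\mathbf B_{I_0}$. Let $R(\xi)$ be the operator which multiplies $\mathbf b_i$ by $P_i(1,\xi)$. It is a polynomial in $\xi$, independent of $\varepsilon$, with $R(0)=1$. If $\|z\|_n$ is bounded then so is $u$, and on $I_0$
$$\varphi^{-n}z=R(p^n\varepsilon/t)\,u+O(p^{-nq}).\tag{3.5.1}$$

**3.6** Fix these choices for $q=1$ and $\varepsilon=p^k$, and write $u_n(x)$ for the vector $u$ attached to $y(x)$. Define
$$\ell:\mathbf V\otimes\mathbf C_p\to\mathbf C_p^d,\quad \sum a_i\theta(\mathbf b_i)\mapsto(a_i)_{w_i\leq h},\qquad\mathcal F_n(x)=\ell\theta u_n(x).$$
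Since $P_i(0,\varepsilon)\neq0$ exactly when $w_i\leq h$, the maps $\mathcal F_n$ and $\mathcal E_n$ differ by an invertible diagonal matrix. For a finitely generated $\Lambda$-module $J$ mapping to $(M/M_{\rm tors})[1/p]$ put
$$v_n(J)=\min_{x_1,\dots,x_d\in J}v\big(\det(\mathcal F_n(x_1),\dots,\mathcal F_n(x_d))\big).$$

**Proposition 3.7**

*For $x\in M$ we have $y(x)\in\mathbf V\otimes\mathcal O$, and the approximations (2.3.1) may be taken in $D^\dagger(\mathbf V)$. The map $x\mapsto y(x)^\partial$ induces an isomorphism $M\otimes_\Lambda\mathbf A\cong\mathbf T\otimes\mathbf A$.*

**Proof**

On the boundary circles $\mathfrak m$ is an isometry for the basis $\varphi^{n-n_0}\mathbf d$, so it changes the norm defined by $T$ by a factor of at most $p^{2/3}$. Hence $y(x)$ is bounded. By (3.5.1) it lies within $O(p^{-n})$ of $\varphi^nu_n(x)\in D_n$ on $I_n$. The Laurent series version of Lemma 2.2, in the basis $\mathbf d$, gives the first assertion.

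It follows that $y(x)^\partial\in D(\mathbf V)$. Moreover $|y(x)^\partial|_0=|(1-\varphi)x|_0$, since non-zero values of $|\cdot|_0$ are integral powers of $p$. Suppose that $y(x)^\partial\in pD(\mathbf T)$. Then the reduction of $x$ lies in the finite group $(D(T)/p)^{\varphi=1}$, so $\omega_nx\in pM$ for some $n$. Thus
$$M\otimes_\Lambda\mathbf F_p((X-1))\longrightarrow D(\mathbf T)/p$$
is injective. Both sides have the same dimension, and Nakayama's lemma completes the proof. □

## 4 Determinants of dual exponentials

**Theorem 4.1**

*Let $x_1,\dots,x_d\in M$ and put $\Delta_n=\det(\mathcal F_n(x_1),\dots,\mathcal F_n(x_d))$. There is an $m$ such that, on each residue class modulo $m$, either $\Delta_n=0$ for all large $n$ or $p^nv(\Delta_n)$ is regular.*

**4.2** The proof is given in §4.4, after a proposition which recovers a function from its boundary value. Put
$$U=\textstyle\bigwedge^d\mathbf V,\qquad Z=y(x_1)\wedge\dots\wedge y(x_d)\in U\otimes\mathcal O.$$
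Let $\mathcal I$ be the inertia group, acting diagonally, and $\kappa$ the cyclotomic character. For $g\in\mathcal I$ put
$$Z_{g,n}=\varphi^{-n}(gZ),\qquad\varepsilon_{g,n}=p^{n+k}/\kappa(g).$$
By §3.4(ii) and (3.5.1), for every $q$ there is a polynomial $R(\xi)$ over $\mathrm{End}(U)\otimes\mathbf B_{I_0}$, with $R(0)=1$, such that on $I_0$
$$Z_{g,n}=R(\varepsilon_{g,n}/t)\,u_{g,n}+O(p^{-nq}),\tag{4.2.1}$$
where $u_{g,n}$ is holomorphic and bounded. Implied constants may depend on $g$ and $q$.

**Proposition 4.3**

*Let $E=\mathbf Q_{p^m}$ and let $W\subset U_E=U\otimes E$ be the smallest $\mathcal I$-stable $E$-subspace with $Z^\partial\in W\otimes_E\mathbf B$. Let $W^\sharp\subset U_E$ be a subspace containing every $\mathcal I$-stable subspace whose composition factors all occur in $W$. Then $Z\in W^\sharp\otimes_E\mathcal O$.*

**Proof**

Fix $q$ and $R$ as in (4.2.1). Let $\varepsilon$ be an indeterminate, and let $\mathcal A$ be the ring of elements $\sum f_i\varepsilon^i\in\mathcal O[\varepsilon]/\varepsilon^q$ with each $t^if_i$ holomorphic. Numbers are substituted for $\varepsilon$ in the representative of least degree. Throughout, $s$ denotes a pair $(g,n)$ with $n$ large and divisible by $m$.

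*Step 1: removing the poles.* Call $S\in1+\varepsilon\,\mathrm{End}(U)\otimes\mathcal O[\varepsilon]/\varepsilon^q$ a *frame* if it has entries in $\mathcal A$, is defined on $(0,r_0]$, and $S^{-1}\cdot\varphi^j(R)(\varepsilon/t)$ is holomorphic on $I_j$ for every $j\geq0$.

Frames exist. Suppose the condition holds modulo $\varepsilon^l$. The coefficient $\pi_j$ of $\varepsilon^l$ has a pole of order at most $l$, and $\delta_j(\pi_j)\to0$ because $\|1/t\|_j\to0$. By §2.3 there is an $f$ with these polar parts, and we replace $S$ by $S(1+f\varepsilon^l)$.

Two frames differ by a matrix over $\mathbf B^\dagger[\varepsilon]/\varepsilon^q$, by §2.1(b). Also, if $S$ is a frame then so is $\varphi^{-m}(S)(\varepsilon/p^m)$.

Fix a frame. Apply $\varphi^j$ to (4.2.1) for $(g,n+j)$. This shows that $\delta_j(S^{-1}(\varepsilon_s)Z_s)=O(p^{-nq})$ uniformly in $j\geq0$. By (2.3.1) there are bounded vectors $z_s\in U\otimes\mathbf B_0^\dagger$ with
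$$S^{-1}(\varepsilon_s)Z_s=z_s+O(p^{-nq}),\tag{4.3.1}$$
uniformly on all the circles $r_j$.

Write $U_E=W\oplus W'$ and $z_s=(a_s,b_s)$. The image of $W\otimes\mathbf B[\varepsilon]/\varepsilon^q$ under $(S^\partial)^{-1}$ is the graph of a map $G=\sum_{0<i<q}G_i\varepsilon^i$, with $G_i\in\mathrm{Hom}(W,W')\otimes\mathbf B$. Since $Z_s^\partial\in W\otimes\mathbf B$,
$$|b_s-G(\varepsilon_s)a_s|_0=O(p^{-nq}).\tag{4.3.2}$$

*Step 2: the $G_i$ are defined over $\mathbf B^\dagger$.* Let $1\leq l\leq q$ and suppose that $G^{<l}=\sum_{i<l}G_i\varepsilon^i$ is defined over $\mathbf B^\dagger_{j_0}$. Write $\|\cdot\|=\sup_{j\geq j_0}|\cdot|_{r_j}$. Modulo $\varepsilon^l$ we have
$$(-G^{<l},1)\,S^{-1}=H\cdot(-Q,1),$$
with $H\equiv1$ and $Q\equiv0$ modulo $\varepsilon$, both having entries in $\mathcal A$.

The map $Q$ is characterised by two properties: $Q^\partial=0$, and $S^{-1}$ carries its graph to a graph defined over $\mathbf B^\dagger$. These properties do not depend on the frame. Hence $\varphi^{-m}(Q)(\varepsilon/p^m)=Q$. Thus $t^i$ times the $i$-th coefficient of $Q$ is holomorphic and $\varphi^m$-invariant, so it is constant. We may therefore write $Q=Q_0(\varepsilon/t)$ with $Q_0\in\mathrm{Hom}_E(W,W')[\xi]/\xi^l$.

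Put $\alpha_s=(-Q_0(\varepsilon_s/t),1)Z_s$ and $\beta_s=b_s-G^{<l}(\varepsilon_s)a_s$. Then $\beta_s$ is defined over $\mathbf B^\dagger_{j_0}$, and (4.3.1) and (4.3.2) give
$$\alpha_{g,n+m}=\varphi^{-m}\alpha_{g,n},\qquad\|\beta_s-H(\varepsilon_s)\alpha_s\|=O(p^{-nl}),\qquad|\beta_s|_0=O(p^{-nl}).$$
Choose $C\geq1$ exceeding the implied constants and let $C_n=\max(C,p^{nl}\|\alpha_{g,n}\|)$. Convexity of $\log|\beta_s|_r$ on $[0,r_{j_0}]$ bounds $\beta_s$, and hence $\alpha_s$, on the circles $r_j$ with $j\geq j_0+m$. It gives
$$C_{n+m}\leq p^{ml}\,C\,C_n^{1/p^m}.$$
So $C_n$ is bounded, that is,
$$\|\alpha_s\|=O(p^{-nl}),\qquad\|\beta_s\|=O(p^{-nl}).\tag{4.3.3}$$

Now suppose $l<q$. The $\mathbf B$-span of the vectors $\varphi^{-mi}(gZ^\partial)$ is stable under $\varphi^{-m}$ and $\mathcal I$. It descends to $E$, and so equals $W\otimes\mathbf B$. Choose pairs $(g,i)$ giving a basis. Let $a^{(n)}$ and $\beta^{(n)}$ be the matrices whose columns are $a_s$ and $\beta_s/\varepsilon_s^l$ for $s=(g,n+mi)$.

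By (4.3.1) and (2.3.1), $a^{(n)}$ is as close as we please, for large $n$, to $\varphi^{-n}a'$, where $a'\in GL(\mathbf B^\dagger)$ approximates the matrix of the chosen basis. Hence $a^{(n)}$ is invertible over $\mathbf B^\dagger_{j_0}$ with bounded inverse. By (4.3.2), $G_l$ is the $p$-adic limit of $\beta^{(n)}(a^{(n)})^{-1}$, and by (4.3.3) this sequence is bounded in $\mathbf B^\dagger_{j_0}$. Comparing Teichmüller expansions shows that $G_l$ is defined over $\mathbf B^\dagger_{j_0+1}$. This completes the induction.

*Step 3: the action of inertia.* Take $l=q$ and let $\mathcal W\subset U_E[\xi]/\xi^q$ be the graph of $Q_0$. By (4.3.3), every linear form $\Psi(\xi)$ which kills $\mathcal W$ satisfies
$$|\Psi(\varepsilon_{g,0}/t)\,gZ|_{r_j}=O(p^{-jq})\qquad\text{for all }g\in\mathcal I.\tag{4.3.4}$$
No other graph reducing to $W$ has this property, since the first non-zero coefficient of the difference of two such graphs would kill every $gZ^\partial$. On the other hand, for $g'\in\mathcal I$ we have $g'(\varepsilon_{g,0}/t)=\varepsilon_{g'g,0}/t$, so $g'\mathcal W$ does have the property. Thus $\mathcal W$ is $\mathcal I$-stable.

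The quotients $\xi^i\mathcal W/\xi^{i+1}\mathcal W$ are isomorphic to $W$. Therefore the $q$ coefficient maps $\mathcal W\to U_E$ take values in $W^\sharp$. By (4.3.4), the image $\overline Z$ of $Z$ modulo $W^\sharp$ satisfies $|\overline Z|_{r_j}=O(p^{-jq})$.

This holds for every $q$. If $t^e\overline Z$ is holomorphic, its norm on the circles $r_j$ therefore tends to zero. By convexity this forces $\overline Z=0$. □

**4.4** *Proof of Theorem 4.1*

The form $\ell_U=\bigwedge^d\ell$ is the projection of $U\otimes\mathbf C_p$ onto the Hodge–Tate component of weight $\sum_{w_i\leq h}(w_i-h)$. This is the smallest weight, and it has multiplicity one. Let $\mathfrak K$ be the kernel of $\ell_U$ on $U\otimes\breve{\mathbf Q}_p$. By the Hodge–Tate decomposition, $\mathfrak K$ is the largest $\breve{\mathbf Q}_p[\mathcal I]$-submodule none of whose composition factors acquires that weight after extension of scalars to $\mathbf C_p$.

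Now $\sigma$ permutes the finitely many isomorphism classes of composition factors of $U\otimes\breve{\mathbf Q}_p$. Hence $\sigma^m\mathfrak K=\mathfrak K$ for some $m$. Fix a class $c$ modulo $m$, and let $W^\sharp\subset U_E$ be the descent of $\sigma^c\mathfrak K$ to $E=\mathbf Q_{p^m}$.

Suppose first that $Z^\partial\notin W^\sharp\otimes\mathbf B$. Let $Z'\in U\otimes\mathbf B^\dagger$ approximate $Z$ to within $\delta$. By (3.5.1) we have $\Delta_n=\ell_U\theta\varphi^{-n}Z'+O(\delta)$ for large $n$. For small $\delta$, Lemma 2.4(ii) shows that the error does not affect the valuation, and Lemma 2.4(i) gives regularity.

Suppose instead that $Z^\partial\in W^\sharp\otimes\mathbf B$. The description of $\mathfrak K$ shows that Proposition 4.3 applies. So $\iota_nZ\in\mathfrak K\otimes\mathbf B_{\rm dR}$ for large $n\equiv c$. Being $\mathcal I$-stable, this space is $\mathcal D'\otimes\mathbf B_{\rm dR}$ for a subspace $\mathcal D'\subset\bigwedge^d\mathcal D\otimes\breve{\mathbf Q}_p$.

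The reduction of $\iota_nZ$ modulo $t$ is $\det(\mathcal E_n(x_i))\,\mathbf e$, where $\mathbf e=\bigwedge_{w_i\leq h}\mathbf e_i$. If $\Delta_n\neq0$ it follows that $\mathbf e\in\mathcal D'$. Then $\bigwedge_{w_i\leq h}t^{w_i}\mathbf e_i$ lies in $\mathfrak K\otimes\mathbf B_{\rm dR}^+$. This is impossible, because $\ell_U\theta$ does not kill it. □

## 5 The local lattices

Let $n_1$ be large. Let $J$ be a free $\Lambda$-submodule of $(M/M_{\rm tors})[1/p]$ which contains $\omega_{n_1-1}(M/M_{\rm tors})$, and in which $J\cap(M/M_{\rm tors})$ has finite index. Put
$$J_n=\{x\in J:\mathcal E_j(x)=0\text{ for }n_1\leq j<n\}.$$
This module contains $\omega_{n-1}J$. It is free, because $J/J_n$ has no $p$-torsion.

**Theorem 5.1**

*The sequence $p^nv_n(J_n)$ is regular.*

We shall construct bases of $J_n$ over successively larger regions, finishing in §5.4. Bases are written as rows, and $J$ is identified with its image under $y$.

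**5.2** *Bases on the annuli*

By Proposition 3.7, the image of a basis of $J$ is approximated by a basis of $D^\dagger(\mathbf T)$. Hence, for large $j$, $J\otimes\mathcal R_j$ is the whole module of sections of type $p^k$. For $n>j$ it follows that $J_n\otimes\mathcal R_j$ has the basis $\mathbf c^{(j)}$ with members
$$p^{jw_i'}\,t^{w_i'-w_i}P_i(t,p^k)f_i^{(j)}.$$
Put $\mathbf b_i'=t^{w_i'-w_i}\mathbf b_i$, so that $\varphi^j\mathbf b'$ is a basis of $D'$ on $I_j$. On the boundary circles $\mathbf c^{(j)}=\varphi^j(\mathbf b')(1+O(p^{-j}))$, with an error which is block upper triangular for the flag.

By the Dieudonné–Manin classification over the extended Robba ring, and its compatibility with the slope filtration ([13]; [15] §4.2), $D'$ acquires a basis $\mathbf p$, adapted to the flag, such that
$$\varphi^{e}\mathbf p=\mathbf p\,\Pi$$
for some $e\geq1$. Here $\Pi$ acts on the successive blocks by scalars $p^{a_1},p^{a_2},\dots$ with integers $a_1<a_2<\cdots$. This equation extends $\mathbf p$ to all $r>0$. Put $\Pi_j=\Pi^{\lfloor j/e\rfloor}$.

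Write $\mathbf p=\varphi^j(\mathbf b')B_j$ on $I_j$. Since $B_{j+e}=\varphi^e(B_j)\Pi^{-1}$, the block triangular matrices $B_j\Pi_j$ and their inverses are bounded. The basis $\mathbf p^{(j)}=\mathbf c^{(j)}B_j$ of $J_n\otimes\mathbf B_{I_j}$ therefore satisfies
$$\mathbf p^{(j)}\Pi_j=\mathbf p\,\Pi_j\,(1+O(p^{-j}))\tag{5.2.1}$$
on the boundary circles, again with block upper triangular error. Fix $j_1\geq n_1$ so that all this holds, with errors at most $1/p$, for $j\geq j_1$.

**5.3** *A basis on $[r_n,\infty]$*

We first extend the flag across the disc $r\geq r_{j_1}$. Let $\mathcal H$ be the ring of analytic functions on $|X-1|<1$. By ([16] §§4.3–4.4), $M\otimes_\Lambda\mathcal H$ is the $\mu_{p-1}$-invariant part of $D_{\rm rig}(V)^{\psi=1}$. Moreover, for any $(\varphi,\Gamma)$-module of rank $a$ over the Robba ring, the corresponding $\mathcal H$-module has rank $p^{k-1}a$.

Each step of the flag is a sum of $p^{k-1}$ copies of a saturated $(\varphi,\Gamma)$-submodule of $D_{\rm rig}(V)$, and its saturation in $N_j$ is preserved by $\mathfrak m$. So $y$, extended by continuity, maps a submodule of $M\otimes\mathcal H$ of the full rank into that step. Since the functions on a closed disc form a principal ideal domain, $J_{j_1}\otimes\mathbf B_{j_1}^+$ has a basis $\Omega$ which is adapted to the flag on the circle $r_{j_1}$. It is also a basis of $J_n\otimes\mathbf B_{j_1}^+$ for $n\geq j_1$.

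Apply Lemma 2.2(ii) to the diagonal blocks of the transition matrices between the $\mathbf p^{(j)}$. We obtain block diagonal matrices $h_j$, with $\|h_j-1\|_j\leq1/p$, such that the $\mathbf p^{(j)}h_j$ agree on the graded pieces of the flag. Next apply §2.1(d) to each block on the circle $r_{j_1}$. After changing $\Omega$, we obtain a block diagonal $Y_0\in GL(\mathbf B_{j_1}^\dagger)$ such that the bases
$$\Omega\,\Pi_n,\qquad\mathbf p^{(j)}h_jY_0\,\Pi_n\quad(j_1\leq j<n)$$
agree on the graded pieces on every common circle.

By (5.2.1) and the ordering of the $a_i$, the transition matrix on the circle $r_j$ is $1+O(p^{-j}p^{-(n-j)/e})$. This tends to $1$ as $n\to\infty$, uniformly in $j$. Lemma 2.2(ii) now glues these bases, after small corrections, to a basis $\Omega_n$ of $J_n\otimes\mathbf B_n^+$.

Let $\eta>0$ be small. Below, the constants in $O(\eta)$ are independent of $\eta$ and $n$, but $n$ is taken large in terms of $\eta$. Since $h_j-h_{j-1}\to0$, Lemma 2.2(i) shows that for large $j$ the $h_j$ lie within $\eta$ of a single matrix over $\mathbf B^\dagger$. Hence there is $Y_\eta\in GL(\mathbf B^\dagger)$, with $|Y_\eta^{\pm1}|_0$ bounded independently of $\eta$, such that on the circle $r_n$
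$$\Omega_n=\mathbf p\,\Pi_nY_\eta\,(1+O(\eta)).\tag{5.3.1}$$

**5.4** *Proof of Theorem 5.1*

Fix the remainder $c$ of $n$ modulo $e$. From now on extend scalars from $\Lambda$ through $\varphi^{-n}$, so that the circle $r_n$ becomes the circle $r_0$.

Let $\mathbf a$ be a basis of $\mathbf T$ and $\mathbf x$ a basis of $J$. By Proposition 3.7, $y(\mathbf x)$ is within $\eta$ of $\mathbf aY'$ for some $Y'\in GL(\mathbf A\cap\mathbf B^\dagger)$. Since $\varphi^{-n}\omega_{n-1}$ is a unit in $\mathbf A\cap\mathbf B_0^\dagger$,
$$\mathbf a_n=\mathbf x\,\varphi^{-n}(Y')^{-1}$$
is a basis of $J_n\otimes(\mathbf A\cap\mathbf B_0^\dagger)$. Its images under $\varphi^{-n}y$ and under $u_n$ are both $\mathbf a(1+O(\eta))$ on $I_0$.

We have $\varphi^{-n}(\mathbf p\,\Pi_n)=\varphi^{-c}\mathbf p$. By §2.1(d), on the circle $r_0$,
$$\varphi^{-c}\mathbf p=\mathbf a\,\Theta P,\qquad\Theta\in GL(\mathbf A\cap\mathbf B_0^\dagger),\quad P\in GL(\mathbf B_0^+),$$
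where $\Theta$ and $P$ depend on neither $n$ nor $\eta$. With $Y_n=\varphi^{-n}Y_\eta$, equation (5.3.1) says that $\mathbf a_n\Theta PY_n(1+O(\eta))$ is a basis of $J_n\otimes\mathbf B_0^+$.

We next replace $P$ by a constant. Reduction modulo the maximal ideal of $\mathcal O_{\mathbf C_p^\flat}$ maps $P$ to some $P_\infty\in GL(\breve{\mathbf Q}_p)$. Put $P'=P_\infty^{-1}P$. For some $\pi\in\mathbf C_p^\flat$ with $0<|\pi|<1$, both $P'^{\pm1}-1$ lie within $\eta$ of matrices over $[\pi^2]\mathbf A^+[1/p]$. Truncating the expansions of $Y_\eta^{\pm1}$ shows that, for large $n$, both $Y_n^{\pm1}$ lie within $\eta$ of matrices over $[\pi^{-1}]\mathbf A^+[1/p]$. Thus $Y_n^{-1}P'Y_n$ and its inverse are within $O(\eta)$ of bounded matrices over $\mathbf B_0^+$. Those matrices are invertible, their product being close to $1$.

We may therefore replace $P$ by $P_\infty$, and then by an approximation $P_0$ defined over a finite unramified field. Split the remaining factor $1+O(\eta)$ into factors over $\mathbf B_0^\dagger$ and $\mathbf B_0^+$ by Lemma 2.2(ii). We find that
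$$\mathbf a_n\Theta\,(1+O(\eta))\,P_0Y_n,$$
where the error is now a matrix over $\mathbf A\cap\mathbf B_0^\dagger$, is a basis of $J_n$ over both $\mathbf B_0^\dagger$ and $\mathbf B_0^+$. By §2.1(d) it is a basis over $\mathbf A^+[1/p]$.

Restrict $n$ to a smaller residue class on which $\sigma^nP_0$ is constant. By §2.1(d) we have $\sigma^n(P_0)Y_\eta\in\Xi\cdot GL(\mathbf A^+[1/p])$ with $\Xi\in GL(\mathbf A\cap\mathbf B^\dagger)$ independent of $n$. Then
$$\mathbf a_n\Theta\,(1+O(\eta))\,\varphi^{-n}(\Xi)$$
is a basis over both $\mathbf A^+[1/p]$ and $\mathbf A$, and so is a basis of $J_n\otimes\mathbf A^+$.

It follows that $v_n(J_n)$ is the least valuation of a $d\times d$ minor of
$$\ell\circ\theta(\Theta)\circ\theta\varphi^{-n}(\Xi)+O(\eta).$$
For large $n$ the matrices $\theta\varphi^{-n}(\Xi)^{\pm1}$ have norm at most $2$. So the largest minor of the main term is bounded below independently of $\eta$, and for small $\eta$ the error may be ignored. Apply Lemma 2.4(i) to the form $\bigwedge^d(\ell\theta(\Theta))$ and the columns of the invertible matrix $\bigwedge^d\Xi$. □

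## 6 Selmer groups

**6.1** We use a device of Kobayashi [17]. For a projective system $(Y_n)$ of finitely generated $\mathbf Z_p$-modules put
$$\nabla_nY=\mathrm{length}\,\ker(Y_n\to Y_{n-1})-\mathrm{length}\,\mathrm{coker}(Y_n\to Y_{n-1}).$$
In every system below, $Y_n$ is a $\Lambda/\omega_n$-module and $Y_{n-1}\otimes\mathbf Q_p=(Y_n/\omega_{n-1})\otimes\mathbf Q_p$. This property passes to kernels and cokernels. For such systems of bounded rank, $\nabla_n$ is defined for large $n$ and is additive in exact sequences.

Call a system *good* if it has bounded rank and $\nabla_nY$ is regular. For a finitely generated torsion $\Lambda$-module $P$, the structure theorem shows that $(P/\omega_n)$ is good. So is $(P[\omega_n])$, with transition maps $\omega_n/\omega_{n-1}$.

**6.2** *Proof of Theorem 1.5*

If $F\cap\mathbf Q_\infty=\mathbf Q_e$ then $F\otimes\mathbf Q_{n+e}\cong F_n^{p^e}$. By Shapiro's lemma we may therefore assume that $F=\mathbf Q$. The hypotheses are symmetric in $V$ and $V^*(1)$, so it suffices to treat $A=\mathrm{Hom}(T,\mu_{p^\infty})$ in place of $V/T$.

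Take $k$ and $\Lambda$ as in §3, and let $L_n=\mathbf Q_{n+k-1}$, the fixed field of $\gamma^{p^n}$. Let $\Sigma$ consist of $p$, $\infty$ and the ramified primes. Put
$$H_n^i=H^i(G_\Sigma(L_n),T),\qquad\mathcal S_n=\bigoplus_{v\mid\Sigma}H^1(L_{n,v},T)/H^1_f,\qquad\mathcal X_n=H^1_f(L_n,A)^\vee.$$
The module $\mathcal S_n$ is torsion-free, of rank $dp^n+O(1)$ ([4] §3). Poitou–Tate duality gives an exact sequence, compatible with corestriction,
$$0\to H^1_f(L_n,T)\to H^1_n\to\mathcal S_n\to\mathcal X_n\to H^2_n\to\bigoplus_{v\mid\Sigma}H^2(L_{n,v},T)\to H^0(L_n,A)^\vee\to0.\tag{6.2.1}$$

Write $\mathbf H^i$ and $\mathbf H^i_{\rm loc}$ for the global and semi-local Iwasawa cohomology (see [24]). In both cases $H^2$ at level $n$ is $\mathbf H^2/\omega_n$, and $H^1$ at level $n$ is an extension of $\mathbf H^2[\omega_n]$ by $\mathbf H^1/\omega_n$. The module $\mathbf H^2_{\rm loc}$ is finitely generated over $\mathbf Z_p$. By (H2) and (6.2.1), $\mathbf H^2$ is torsion and $\mathbf H^1$ has rank $d$. In particular, the last three systems in (6.2.1) are good.

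*The free parts.* By (H2), restriction identifies the spaces $H^1_f(L_n,V)$ for large $n$. The images of $H^1_f(L_n,T)$ form an increasing sequence of lattices in this space. The quotient of any two embeds in a kernel of restriction on $H^1(\,\cdot\,,V/T)$, whose order is at most $|H^0(\mathbf Q_\infty,V/T)|$. This is finite by (H1), so the lattices stabilise, and corestriction acts on them as $p$. The torsion subgroups $H^0(L_n,V/T)$ also stabilise. Thus $(H^1_f(L_n,T))$ is good.

The same argument for $V^*(1)$ shows that the torsion-free quotients of the $\mathcal X_n$ stabilise. Therefore, for large $n$,
$$\nabla_n\mathcal X=\mathrm{length}\,Ш(L_n,A)-\mathrm{length}\,Ш(L_{n-1},A).\tag{6.2.2}$$

*Reduction to Iwasawa modules.* Let $\widetilde J_{n+1}$ be the kernel of $\mathbf H^1_{\rm loc}\to\mathcal S_n$. The cokernel is the quotient of $\mathbf H^2_{\rm loc}[\omega_n]$ by the image of the local groups $H^1_f$. For large $n$ the module $\mathbf H^2_{\rm loc}[\omega_n]$ is constant, restriction induces the identity on it, and corestriction induces $p$. The images of $H^1_f$ thus increase and stabilise, so the cokernels form a good system.

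Choose a free submodule $\mathcal N\subset\mathbf H^1$ of rank $d$. By §6.1, the kernels and cokernels of $\mathcal N/\omega_n\to H^1_n$ are good. Consider the two-term complexes
$$\mathcal C_n=[\mathcal N/\omega_n\to\mathbf H^1_{\rm loc}/\widetilde J_{n+1}].$$
The map $\mathcal C_n\to[H^1_n\to\mathcal S_n]$ has good kernels and cokernels in both degrees. Hence the cohomology of $\mathcal C_n$ has bounded rank.

The map $\mathcal C_n\to\mathcal C_{n-1}$ is surjective, with kernel
$$[\,\omega_{n-1}\mathcal N/\omega_n\mathcal N\longrightarrow\widetilde J_n/\widetilde J_{n+1}\,].\tag{6.2.3}$$
For large $n$ this complex must be rationally acyclic. So its differential is injective, with cokernel of finite length $l_n$. By (6.2.1) and additivity, $\nabla_n\mathcal X-l_n$ is regular.

*The two determinants.* The kernel $H^1_g/H^1_f$ of $\exp^*$ on $H^1/H^1_f$ at $p$ has bounded dimension ([4] §3), and so does the rational local cohomology away from $p$. For large $n$, neither contributes to the kernel of corestriction. By §3.4(iii) there is therefore an $n_1$ such that
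$$\widetilde J_{n+1}=\widetilde J_n\cap\ker\mathcal E_n\qquad(n\geq n_1).$$
Thus $\mathcal E_n$ identifies (6.2.3) with an inclusion of $\mathbf Z_p[\zeta_n]$-lattices in $K_n^d$. Since $v(\omega_{n-1}(\zeta_n))=1/(p-1)$, we obtain
$$l_n=(p-1)p^{n-1}\Big(\frac d{p-1}+v_n(\mathcal N)-v_n(\widetilde J_n)\Big).$$
In particular $v_n(\mathcal N)$ is finite for large $n$, and Theorem 4.1 shows that $p^nv_n(\mathcal N)$ is regular.

Let $J^0$ be the image of $\widetilde J_{n_1}$ in $M/M_{\rm tors}$ and let $J$ be its reflexive hull. Then $J/J^0$ is finite, $J$ is as in §5, and the image of $\widetilde J_n$ is $J^0\cap J_n$. The decreasing sequence $J^0+J_n$ stabilises. So $J_n=(J^0\cap J_n)+J_{n+1}$ for large $n$, and hence $v_n(\widetilde J_n)=v_n(J_n)$. By Theorem 5.1, $l_n$ is regular.

By (6.2.2) the differences $s_n-s_{n-1}$ are regular, say with period $m$. Summing over a period gives $s_{n+m}-s_n=\alpha_cp^n+\beta$ for large $n\equiv c$, with $\beta$ independent of $c$. The formula follows, with $\mu_c=\alpha_c/(p^m-1)$ and $\lambda=\beta/m$. □

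**6.3** *Proof of Corollary 1.6*

Here $k$ again denotes the weight, and we regard $V=V_f(j)$ as a $\mathbf Q_p$-representation. Its Tate dual is $V_{\bar f}(k-j)$. Over their coefficient field both are absolutely irreducible of dimension two. Since $F_\infty/\mathbf Q$ is abelian, (H1) follows.

By Kato ([12] Theorem 14.2), the Selmer groups of $V$ over abelian fields vanish if $j\neq k/2$. If $j=k/2$, the $\chi$-part vanishes whenever the corresponding twisted central $L$-value is non-zero. By Rohrlich ([28]; see [12] Theorem 13.5), this excludes only finitely many characters $\chi$ unramified outside a given finite set. The same applies to $\bar f$, so (H2) holds and Theorem 1.5 applies. □
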